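# A quasi-polynomial time bound for the total Julia set of the quadratic family

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f_c(z)=z^2+c$, with Julia set $J_c$ and filled Julia set $K_c$. Put
$$\mathbb J=\overline{\{(z,c):z\in J_c\}},\qquad \mathbb K=\{(z,c):z\in K_c\}.$$

**Previous results.** Answering a question of Shub, Braverman and Yampolsky [BY2] proved that $\mathbb J$ is computable. Their algorithm runs two unbounded searches. One of them halts, by Sullivan's theorem and parabolic implosion. This gives no bound on the running time, and I know of none obtained since.

Individual Julia sets can be non-computable [BY1], or computable with arbitrarily high complexity [BBY, RY]. Upper bounds are known for hyperbolic, parabolic, non-recurrent, Feigenbaum and Collet–Eckmann maps, and hence for almost every real $c$; see [DY] and its references. These bounds are not uniform in $c$.

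**New results.** Fix $d\ge2$. We use the usual pixel definition. An algorithm *computes* a closed set $S$ if, given $n$ and a dyadic point $x$ with $O(n)$ bits and coordinates of modulus at most $d$, it halts, outputs 1 when $\operatorname{dist}(x,S)<2^{-n}$, and outputs 0 when $\operatorname{dist}(x,S)>2^{1-n}$.

**Theorem 1.** *There is a constant $C$ such that $\mathbb J$ and $\mathbb K$ are computable in time $O(2^{n^C})$.*

Thus the whole picture at resolution $\varepsilon$ costs $\exp((\log 1/\varepsilon)^{O(1)})$, which is quasi-polynomial in the number of pixels.

The proof rests on two dynamical theorems. Call $c$, or $f_c$, **$\delta$-regular** if every cycle in $\mathbb C$ has a multiplier $\rho$ with
$$|\rho|\ge\delta,\qquad \bigl|\log|\rho|\bigr|\ge\delta .$$
For a hyperbolic component $H$ of the Mandelbrot set, let $c_H:\mathbb D\to H$ be the inverse of the multiplier map.

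**Theorem 2.** *There are absolute constants $\eta,C>0$ such that, in every period, the multiplier has no critical value in $\{|\rho|<1+\eta\}$. Every $c_H$ extends holomorphically to this disc and satisfies $|c_H'|\le C|c_H'(0)|$ there. The parameters that are not $\delta$-regular have area $O(\delta)$ as $\delta\to0$.*

The first assertion answers a question of Belova and Gorbovickis [BG]. Levin [Le] had extended $c_H$, in period $p$, to a region of the form $|\rho-1|>C4^pp^{-1}\log|\rho|$.

The next theorem is an effective Fatou–Sullivan theorem. Put $R_0=d+10$.

**Theorem 3.** *There is a constant $C$ with the following property. Let $\varepsilon$ be small and $N=\lceil\exp((\log1/\varepsilon)^C)\rceil$. Suppose $|c|\le d$, $c$ is $\varepsilon$-regular, and $\operatorname{dist}(z,J_c)\ge\varepsilon$. Then either $|f_c^N(z)|>R_0$, or there is an attracting periodic point $x$ of period at most $N$ with*
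$$|f_c^j(z)-f_c^j(x)|\le Ce^{-j/N}\qquad(j\ge N).$$

**Corollary 4.** *One algorithm, given $k$ and an oracle for a $2^{-k}$-regular $c$ with $|c|\le d$, computes $J_c$ and $K_c$ in time $O(2^{(n+k)^C})$. In particular, for almost every complex $c$ these sets are computable in time $2^{n^{O(1)}}$.*

The exponent $C$ is not made explicit, and time polynomial in $n$ is not claimed.

**Sources of ideas.** Section 3 starts from an identity of Levin and the mass balance for quadratic differentials of Thurston, Epstein [Ep] and Levin [Le]. Rescaling at a typical point follows Benjamini and Schramm [BS]. The use of hyperbolic area in Section 5 is inspired by Ye's proof of Sullivan's theorem [Ye].

## 2. Tools

Write $f=f_c$, and let $P_m=\{f(0),\dots,f^m(0)\}$ be the set of critical values of $f^m$. Implied constants may depend on $d$, but never on a period. Other notation is local to each section.

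Let $\lambda_X$ be the hyperbolic density of a plane domain $X$. The hyperbolic area of $\mathbb C\setminus S$ is $2\pi(|S|-1)$. The density $\lambda_X$ varies by a bounded factor on $B(z,\frac12\operatorname{dist}(z,\partial X))$. For distinct $y,y'\notin X$,
$$\frac1{|z-y|\left(1+\left|\log\left|\frac{z-y}{y'-y}\right|\right|\right)}\lesssim\lambda_X(z)\le\frac2{\operatorname{dist}(z,\partial X)}.\tag{2.1}$$
We use Koebe's theorems freely. We also use Teichmüller's theorem: an annulus surrounding $z$ contains a round annulus centred at $z$ whose modulus is smaller by at most a constant.

**Lemma 2.1.** *Let $B(x_k,s_k)$, $1\le k\le p$, be disjoint discs, $S$ a finite set, and $R,l\ge1$ integers. Let $n_k$ be the least number of discs of radius $2^{-l}s_k$ covering $S\cap B(x_k,Rs_k)$. Then $\sum n_k\le C_R(p+l|S|)$.*

*Proof.* Cover $B(x_k,Rs_k)$ by $O_R(1)$ dyadic squares with side in $(s_k/2,s_k]$. By disjointness, each square is used $O_R(1)$ times. For a square $I$ meeting $S$, let $m_l(I)$ count its $l$-th generation descendants meeting $S$. Counting branchings in the dyadic tree gives $\sum_I(m_1(I)-1)\le|S|$. Telescoping over $l$ generations gives $\sum_I(m_l(I)-1)\le l|S|$. ∎

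**Lemma 2.2.** *Let $q$ be a rational quadratic differential with $O(p)$ zeros and poles, counted with multiplicity. Let $2\le|S|=O(p)$ and $u=\log(|q|/\lambda_{\mathbb C\setminus S}^2)$. The truncation $v$ of $u$ to an interval $[t,t+M]$ has Dirichlet integral $O(pM)$.*

*Proof.* On the sphere, $\Delta u$ consists of point masses and $-2$ times hyperbolic area. Its total variation is $O(p)$. The function $v$ is constant near each singular point, so $\int|\nabla v|^2=-\int(v-t)\Delta u\lesssim pM$. ∎

We compare this with the following lower bound.

**(L)** Let $K$ be compact in a domain $U$. Let $\ell$ be harmonic on $U$ and take values $a<a'$ on $K$. If $v\le t$ on $\{\ell\le a\}$ and $v\ge t+M$ on $\{\ell\ge a'\}$, then $\int_U|\nabla v|^2\gtrsim_{K,U}M^2$.

Indeed, by the maximum principle each of the two sets contains a continuum of definite diameter in a fixed compact subset of $U$. The capacity between such continua is bounded below.

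## 3. Uniform control of multipliers

Let $Tq(z)=\sum_{f(w)=z}q(w)/f'(w)^2$. Let $|T|$ be the corresponding operator on densities, with weights $|f'(w)|^{-2}$. It preserves integrals. For a cycle $Z$ of exact period $p$ and multiplier $\rho\ne0,1$, put
$$A_Z(z)=\sum_{x\in Z}\left(\frac1{(z-x)^2}+\frac{(f^p)''(x)}{\rho(1-\rho)}\,\frac1{z-x}\right).$$
Levin's identity [Le, §3.1] states that
$$A_Z-TA_Z=\frac{d\rho/dc}{\rho}\cdot\frac1{z-c}.\tag{3.1}$$

**Proposition 3.1.** *There is $\eta>0$ with the following property. Let $Z$ have exact period $p$ and $1<|\rho|<1+\eta$. Let $Z'$ be empty, or a cycle of exact period $p$ with multiplier $0<|\rho'|\le1/2$. Then no $q=A_Z+aA_{Z'}$, $a\in\mathbb C$, satisfies $Tq=q$.*

*Proof.* Take a sequence of counterexamples with $|\rho|\to1$. We suppress its index and pass to subsequences freely. Put $g=f^p$.

Expanding $Tq=q$ at infinity gives $q=O(z^{-3})$. Put
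$$E_1=|T||q|-|q|\ge0,\qquad E=|T|^p|q|-|q|=\sum_{j<p}|T|^jE_1 .$$
Integrating outside small discs about the poles gives
$$\int E_1=2\pi\bigl(\log|\rho|+|a|\log|\rho'|\bigr)\le2\pi\log|\rho|,\qquad\int E=p\int E_1.\tag{3.2}$$
The term with $\rho'$ is absent if $Z'$ is empty.

**Step 1: a typical point.** For $z_k\in Z$, let $s_k$ be the largest radius such that $B(z_k,s_k)$ contains no other point of $Z$ and carries the branch of $g^{-1}$ fixing $z_k$. The boundary of this disc meets $Z\cup P_p$. The discs $B(z_k,s_k/2)$ are disjoint.

Let $S$ consist of $Z$, $Z'$, $P_p$ and the zeros of $q$, so that $|S|=O(p)$. The sets
$$N_k(R)=\{|z-z_k|\le Rs_k,\ \operatorname{dist}(z,S)\ge s_k/R\}$$
overlap at most $C_R$ times, since at a common point all the $s_k$ are comparable.

Apply Markov's inequality to Lemmas 2.1 and 2.2, to (3.2), and to the number of zeros, using exceptional proportions with sum less than 1. We obtain one $k$ such that, for all integers $R,l\ge1$ and all $M=2^j\geq 1$:

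1. $S\cap B(z_k,Rs_k)$ is covered by $C_Rl^3$ discs of radius $2^{-l}s_k$;
2. $\int_{N_k(R)}E\le C_R\log|\rho|$;
3. the truncation of $\log(|q|/\lambda^2_{\mathbb C\setminus S})$ to $[-2M,-M]$ has Dirichlet integral at most $C_RM^{3/2}$ on $N_k(R)$;
4. $q$ has boundedly many zeros in $B(z_k,s_k/2)$.

Change coordinate affinely so that $z_k=0$ and $s_k=1$. Let $h$ be the branch of $g^{-1}$ fixing 0. By (1), $S$ converges to a closed set of zero length, whose complement $\Omega$ is connected. By (2.1), $\lambda_{\mathbb C\setminus S}\asymp1$ on compact subsets of $\Omega$.

By Koebe, $|g'|>1/2$ on a definite neighbourhood of 0, which therefore misses $Z'$. Choose a small circle $\{|z|=t\}\subset\Omega$ such that 0 is the only pole of $q$ in $B(0,4t)$ and all zeros in that disc tend to 0. The maximum principle for $z^2q$ gives $\max_{|z|=t}|q|\ge1$. Comparing (L) with (3) for large $M$ shows that
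$$|q|\gtrsim1\quad\text{on each compact subset of }\Omega.\tag{3.3}$$

**Step 2: $g$ tends to the identity.** For a branch $\tilde h$ of $g^{-1}$ on a disc compactly contained in $\Omega$, the function $\varphi_{\tilde h}=\tilde h^*q/q$ is holomorphic. Summing over all branches,
$$\sum\varphi_{\tilde h}=1,\qquad\sum|\varphi_{\tilde h}|=1+E/|q| .$$
By (2) and (3.3), these functions are locally bounded and their limits take values in $[0,1]$. The limits are therefore constant. Two distinct branches cannot both have limit 1.

Put $\varphi=\varphi_h$, so that $\varphi(0)=1$. Up to cancellation, the poles of $\varphi$ in $B(0,t)$ are the boundedly many zeros $x_i\to0$ of $q$, and its zeros are the points $g(x_i)$. Since $|g(x_i)/x_i|\to1$, Jensen's formula shows that the mean of $\log|\varphi|$ on $|z|=t$ tends to 0. Hence $\varphi\to1$ on this circle, and also along any fixed path in $\Omega$ starting from it.

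For almost every $R$, the circle $|z|=R$ lies in $\Omega$ and is joined to $|z|=t$ by a radial segment in $\Omega$. Continue $h$ along the segment and around the circle. It returns to the same branch, because only one branch has limit 1. So $g$ maps a Jordan curve homeomorphically onto $|z|=R$, and $h$ extends univalently to $B(0,R)$.

Thus $h$ is univalent on discs with radii tending to infinity, and is asymptotically affine. By the definition of $s_k$, some point of $Z$ lies on the unit circle. Hence $g$ and $h$ tend to the identity locally uniformly in $\mathbb C$. In particular $\rho\to1$, and $Z'$ leaves every compact set.

**Step 3: symmetry.** The branches $h_j=f^{p-j}\circ h$ of $f^{-j}$, $0\le j\le p$, are univalent on the same discs. So they are asymptotically affine, uniformly in $j$. They commute with $g$, and $h_j(Z\cap B)=Z\cap h_j(B)$ for each fixed disc $B$. We regard them as charts.

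Let $a_j$ be the distance from $h_j(0)$ to the rest of $Z$, with $j$ read modulo $p$. Then $a_j\sim|h_j'(0)|$. If $h_s(0)$ stays bounded, then $a_{j+s}/a_j=(1+o(1))a_s$ uniformly in $j$. Taking the product over $j$ gives $a_s\to1$.

Consequently $Z$ converges to a discrete set $Z_\infty$ with at least two points. The limits of these $h_s$ form an abelian group $\Gamma$ of orientation-preserving Euclidean isometries, acting simply transitively on $Z_\infty$. It is a finite rotation group, or a translation group of rank one or two.

Suppose $K$ is compact and $h_i(K)$ meets $h_j(K)$. Working in the larger of the two charts shows that
$$h_j^{-1}h_i\text{ is close to an element of }\Gamma,\text{ which is nontrivial unless }i\equiv j \pmod p.\tag{3.4}$$
So if the $\Gamma$-translates of $K$ overlap at most $m_K$ times, the same eventually holds for the sets $h_j(K)$, $0\le j<p$.

Put $q_j=h_j^*q$. Since $Tq=q$, the difference $q_j-q_{j+1}$ is the pullback of $q$ through the other preimage under $f$. That preimage is never a pole, so $q_j-q_{j+1}$ is holomorphic on each fixed disc. Moreover $|q_{j+1}|+|q_j-q_{j+1}|=|q_j|+h_j^*E_1$. Summing, and writing $e=\sum_{j<p}h_j^*E_1$,
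$$|q_p|+\sum_{j<p}|q_j-q_{j+1}|=|q|+e,\qquad\int_Ke\le2\pi m_K\log|\rho|.\tag{3.5}$$
Since $q_p/q\to1$, it follows that $q_j/q\to1$ locally uniformly on $\Omega$, uniformly in $j$.

**Step 4: the limiting differential and vector field.** Let $u=\log(|q|/\lambda_{\mathbb C\setminus Z}^2)$. On a compact subset of $\Omega$ we have $u\circ h_j=\log|q|+O(1)$ for all $j$. Suppose $\log|q|$ has large oscillation $3M$ there. Then (L), applied in all $p$ charts, and Lemma 2.2 give $pM^2\lesssim pM$. The oscillation is therefore bounded.

Fix $x\in\Omega$. Then $q_j/|q(x)|\to q_\infty\not\equiv0$ on $\Omega$, uniformly in $j$. By the maximum principle, the convergence extends to $\mathbb C\setminus Z_\infty$, and $q_\infty$ has at most double poles on $Z_\infty$. It is $\Gamma$-invariant. It has finitely many zeros modulo $\Gamma$, because by Hurwitz and (3.4) each free orbit of zeros outside $Z_\infty$ accounts for $p$ zeros of $q$.

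Put
$$\psi=1-\varphi,\qquad\nu=|\rho-1|+|\psi(x)|+|x-h(x)| .$$
By (3.5), $|\psi|-\operatorname{Re}\psi\le e/|q|$. The left side is nonnegative and subharmonic, so it is $O(\nu)$ on compact subsets of $\Omega$. Harnack's inequality for $\operatorname{Re}\psi+C\nu$ then gives $\psi=O(\nu)$ there.

Locally, the function $\int_{h(z)}^z\sqrt q$ has derivative $(1-\sqrt\varphi)\sqrt q$. Hence $z-h(z)=O(\nu)$ on compact subsets of $\Omega$, and so on compact subsets of $\mathbb C$. We obtain
$$\frac{z-h(z)}\nu\to V,\qquad\frac\psi\nu\to\Psi=\frac{Vq_\infty'}{q_\infty}+2V' .$$
Here $V$ is an entire $\Gamma$-invariant vector field vanishing on $Z_\infty$. It is not identically zero, since otherwise all three terms defining $\nu$ would be $o(\nu)$. This excludes rank two, where $V$ would be constant.

The differential $\Psi q_\infty$ is entire, since $q-q_p$ is holomorphic. By (3.3) and (3.5),
$$\int_{\mathbb C/\Gamma}(|\Psi|-\operatorname{Re}\Psi)\,|q_\infty|<\infty.\tag{3.6}$$

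**Step 5: the ends of the quotient.** For a rotation group use the coordinate $w=(z-z_*)^{|\Gamma|}$, where $z_*$ is the centre. In rank one, rotate so that $z+1$ generates $\Gamma$, and use $w=e^{2\pi iz}$. Write
$$q_\infty=Q(w)(dw/w)^2,\qquad V=v(w)\,w\partial_w .$$
We claim that $Q$, $\Psi$ and $v$ are rational.

The function $Q$ has finitely many zeros and poles in $\mathbb C^*$. Suppose it has an essential singularity at an end. On circles approaching that end, the maximum and minimum of $\log|Q|$ then tend to $+\infty$ and $-\infty$ faster than $|\log|w||$. By (2.1), the hyperbolic density contributes only $O(|\log|w||)$ to $u\circ h_j$ on a fixed fundamental sector or strip. So the truncation of $u$ to $[0,1]$ takes both values 0 and 1 on the lift of each such circle. Its Dirichlet integral over a large compact part of the fundamental domain is then arbitrarily large in every chart. This contradicts (3.4) and Lemma 2.2.

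Now (3.6) and subharmonicity bound $-\operatorname{Re}\Psi$ by a power of $|w|$ near each end. So $\Psi$ is meromorphic there. The equation $w(v\sqrt Q)'=\frac12\Psi\sqrt Q$ gives the same for $v$, proving the claim.

Let $\alpha$ and $\beta$ be the orders of $Q$ and $v$ at $w=0$. We show that
$$\alpha\ge1,\qquad\beta\ge0,\tag{3.7}$$
possibly after exchanging the ends in rank one. For a rotation group this just says that $q_\infty$ and $V$ are holomorphic at the centre.

In rank one, let $h_s\to z+1$, and join each $h_j(0)$ to $h_{j+s}(0)$ by a segment. By (3.4), these segments form disjoint simple polygons, which converge to the real axis in every chart. Choose an innermost polygon, with $k$ vertices. Replacing $z$ by $-z$ and $s$ by $p-s$ if necessary, we may assume it is positively oriented.

For fixed large $y$, let $\Pi$ be the parallel polygon with vertices $h_j(iy)$, using the same indices. It is simple, lies inside the first polygon, and encloses no point of $Z$. It encloses no point of $Z'$ either, since $g'\to1$ on $\Pi$ and hence inside it. So $q$ and $g-\mathrm{id}$ are holomorphic inside $\Pi$.

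Each edge corresponds to one positive turn about $w=0$, and the tangent of $\Pi$ turns once in total. By the argument principle, $q$ has $k\alpha-2$ zeros inside $\Pi$, and $g-\mathrm{id}$ has $k\beta+1$. Both numbers are nonnegative and $k\ge2$, which proves (3.7).

**Step 6: the contradiction.** By (3.7), $v$ is a polynomial. It vanishes somewhere in $\mathbb C^*$, so its degree $n$ is at least 1. The function
$$\Psi Q=w(Qv^2)'/v$$
is entire and vanishes at 0. Let $|Q|\asymp |w|^m$ at infinity.

If $m+n\ge0$, then $m+2n\ne0$, so $\Psi$ is asymptotic to a nonzero multiple of $w^n$. The integral (3.6) then diverges. Hence $m+n<0$, so $\Psi Q$ vanishes at infinity and is identically zero. Thus $Qv^2$ is constant. By (3.7) the constant is zero, which is impossible. ∎

**Proof of Theorem 2.** We use the following standard facts ([Mi]; see also [BG]). The multiplier is a proper holomorphic function on the smooth curve of period-$p$ cycles, and has no critical value in $\overline{\mathbb D}$. Where $\rho\ne1$, the period is exactly $p$ and $c$ is a local coordinate. The sheets over $\mathbb D$ are the hyperbolic components.

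A critical point with $1<|\rho|<1+\eta$ would give $TA_Z=A_Z$ by (3.1), contrary to Proposition 3.1. So the multiplier is a covering over $|\rho|<1+\eta$. Each $c_H$ extends to this disc, and the extensions account for all cycles with such multipliers.

Suppose $c_H(\rho)=c_H(\rho')$, where $1<|\rho|<1+\eta$ and $\rho'\in\{1/4,1/2\}$. The attracting multiplier has nonzero derivative, so (3.1) gives an invariant differential $A_Z+aA_{Z'}$. This again contradicts Proposition 3.1. Thus $c_H$ omits the values $c_H(1/4)$ and $c_H(1/2)$ on $1/2<|\rho|<1+\eta$.

Koebe's and Schottky's theorems now give $|c_H-c_H(0)|\lesssim|c_H'(0)|$ on $|\rho|=1+\eta/2$. Decreasing $\eta$ gives the derivative bound.

The image under $c_H$ of $\{|\rho|<\delta\}\cup\{|\log|\rho||<\delta\}$ therefore has area $\lesssim\delta|c_H'(0)|^2\lesssim\delta\operatorname{area}(H)$. Sum over the disjoint components $H\subset B(0,2)$. ∎

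## 4. No iterate is almost the identity

**Proposition 4.1.** *There is an absolute constant $\kappa$ with the following property. If $f$ is $\varepsilon$-regular and $\varepsilon\le1/2$, then no iterate $g=f^p$ is univalent on a disc $B(z_0,R)$ with*
$$|g(z_0)-z_0|\le\varepsilon^\kappa R,\qquad|g'(z_0)-1|\le\varepsilon/8 .$$

*Proof.* We choose a small absolute constant $\theta$, and then a large $\kappa$. Call a quantity *negligible* if it is $O(\varepsilon^{\alpha\kappa})$, where $\alpha>0$ and the implied constant depend only on $\theta$. Put $F=g-\mathrm{id}$. By regularity, $F$ has no zero at which $|F'|\le\varepsilon/4$.

**Step 1: propagation.** Suppose $g$ is univalent on $B(z,r)$, $F(z)/r$ is negligible, and $|F'(z)|\le\varepsilon/8$. We claim that $F/r$ and $F'$ are negligible on $B(z,r/2)$.

Normalize the disc to $\mathbb D$. Then $F$ is bounded on $B(0,0.9)$. Let $t\le1/2$ be maximal with $|F'|\le\varepsilon/4$ on $B(0,t)$. Then $t\gtrsim\varepsilon$, and $F$ has no zero in $B(0,t)$. By Harnack, $F$ is negligible on $B(0,t/2)$. The three circles theorem, with radii $t/2$, $3t/2$ and $0.9$, makes it negligible on $B(0,3t/2)$. So $F'$ is negligible on $B(0,t)$, and $t=1/2$.

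**Step 2: two close orbit points.** Take a counterexample with $p$ minimal, and enlarge $R$ to the radius of univalence of $g$ at $z_0$. Put
$$z_i=f^i(z_0),\qquad D_i=(f^i)'(z_0),\qquad R_i=R|D_i| .$$
By Step 1, the maps $f^i$, $i\le3p$, are univalent on $B(z_0,R/4)$. They commute with $g$. So there is an absolute $b>0$ such that, for $i\le2p$, the map $g$ is univalent on $B(z_i,bR_i)$ and $F/R_i$, $F'$ are negligible there. On these discs, for $s\le p$,
$$F\circ f^s=(f^s)'\,F\cdot(1+\text{negligible}).\tag{4.1}$$

For $i<p$, the radius of univalence of $g$ at $z_i$ is less than $C_0R_i$, with $C_0$ absolute. Otherwise the same transport by $f^{p-i}$ would make $g$ univalent on $B(z_0,2R)$. The radius of univalence is 1-Lipschitz, so $|z_i-z_j|\le10\theta R_i$ implies $R_i\asymp R_j$.

We claim that $|z_i-z_j|<\theta R_i$ for some distinct $i,j<p$. Otherwise the discs $B(z_i,\theta R_i/2)$ are disjoint. By Lemma 2.1, for some $i$ the set $P_p\cap B(z_i,4C_0R_i)$ is covered by $C_\theta l$ discs of radius $2^{-l}R_i$.

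Take $l$ large in terms of $\theta$. There is then a circle about $z_i$ with radius between $2C_0R_i$ and $3C_0R_i$, and a radial segment joining it to $B(z_i,bR_i/2)$, both at distance $\gtrsim_\theta R_i$ from $P_p$. Consider a point $w$ of these curves where $F/R_i$ and $F'$ are negligible. The inverse branch at $g(w)$ extends to a disc of radius $\gtrsim_\theta R_i$, so $g$ is univalent on a comparable disc about $w$.

Applying Step 1 a bounded number of times makes $F/R_i$ negligible on the circle, and hence inside it. Then $g$ is univalent on $B(z_i,C_0R_i)$, a contradiction.

**Step 3: closing the orbit.** Put $\tau=|F(z_0)|/R>0$, and define
$$A_s=f^s-\frac sp\,F\circ f^s,\qquad\zeta_i=A_i(z_0).$$
By (4.1), for $0\le i,s\le p$ we have $\zeta_{i+p}=\zeta_i$ and $A_s(\zeta_i)=\zeta_{i+s}$, up to negligible multiples of $\tau R_i$ and $\tau R_{i+s}$ respectively. Also $A_s'=(1+O(\theta))D_{i+s}/D_i$ on $B(z_i,10\theta R_i)$, and $D_{i+p}/D_i-1$ is negligible. From now on, read indices modulo $p$.

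Let $a=\min_{i\ne j}|\zeta_i-\zeta_j|/R_i$. Then $a\le2\theta$. Suppose the minimum is attained with $j-i\equiv s$, where $0<s<p$, and put $e_i=\zeta_{i+s}-\zeta_i$. Transporting the minimizing pair by the maps $A_t$ gives constants $e$ and $\mu$, with $|e|=aR$, such that for all $i$,
$$e_i/D_i=(1+O(\theta))e+\text{negligible}\cdot\tau R,\qquad D_{i+s}/D_i=(1+O(\theta))\mu.\tag{4.2}$$
Taking the product over $i$ gives $|\mu|=1+O(\theta)$.

*Case $a<\tau/10$.* Then $|e_i|\le|F(z_i)|/9$ for all $i$. Put $s'=\min(s,p-s)$, and use $i=0$ or $i=p-s$ to compare $\zeta_{s'}$ with $z_0$. Since $F'$ is negligible, so is $F(z_{s'})/F(z_0)-1$. By (4.1), $D_{s'}-1$ is negligible. Also $|z_{s'}-z_0|\le\frac34|F(z_0)|$. Thus $f^{s'}$ is a counterexample on $B(z_0,R)$, contrary to minimality.

*Case $a\ge\tau/10$.* Consider the closed polygon $\zeta_0,\zeta_s,\zeta_{2s},\dots$, which has $k\ge2$ vertices. By (4.2), the length of each edge is at most $1+O(\theta)$ times the distance from either endpoint to any other vertex.

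Two such edges cannot cross, because a convex quadrilateral has a side at most $1/\sqrt2$ times its longer diagonal. So for $k\ge3$ the polygon is simple. Its exterior angles $\alpha_i$, at the ends of the edges $e_i$, are at most $2\pi/3+O(\theta)$ in absolute value. They satisfy $\alpha_i=\alpha_0+O(\theta)$ and $\sum\alpha_i=\pm2\pi$. For $k=2$, put both angles equal to $\pi$.

Since $F'$ is negligible on the polygon, $F$ has no zero on or inside it. Let $\omega_i$ be the variation of $\arg F$ along $e_i$. Then $\sum\omega_i=0$. Transport by $A_i$ gives $\omega_i=\omega_0+O(\theta)$, and
$$\beta_i:=\arg\frac{F(\zeta_i)/e_i}{F(\zeta_0)/e_0}=O(\theta).$$
Therefore $\omega_i-\alpha_i=\beta_{i+s}-\beta_i+2\pi n$, with an integer $n$ independent of $i$. Summing gives $kn=\pm1$, which is impossible. ∎

## 5. Long orbits of discs

In this section $\varepsilon$ is small and $\Lambda=1/\varepsilon$. *Quasi-polynomial* means at most $\exp((\log\Lambda)^C)$.

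**Proposition 5.1.** *Let $f$ be $\varepsilon$-regular. Let $z_0,\dots,z_N$ be an orbit in $B(0,2R_0^2)$, with $r_j=|(f^j)'(z_0)|>0$. Assume:*

*(a) the discs $B(z_j,\varepsilon r_j)$ are pairwise disjoint, and miss $J_c$ and $\{f^k(0):k\ge0\}$;*

*(b) no $z_j$ is within hyperbolic distance 2, in its Fatou component, of an attracting periodic point of period at most $N$.*

*Then $N$ is quasi-polynomial.*

We keep these hypotheses throughout the section.

### 5.1. Every point has a close predecessor

**Lemma 5.2.** *For $1\le n\le N$ we have $\min_{i<n}|z_i-z_n|\lesssim\Lambda r_n$. Consequently, if $\varepsilon r_n\le t<\varepsilon$, then some $i<n$ satisfies $t<|z_i-z_n|\le\Lambda^3t$.*

*Proof.* Call the minimum $8s$, and put $B=U_n=B(z_n,s)$. For $k=n-1,\dots,0$, let $W_k$ be the component of $f^{-1}(U_{k+1})$ containing $z_k$. Let $U_k$ be the component of $W_k\setminus\overline{2B}$ containing $z_k$.

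If $2B\subset W_k$, then $f^{n-k}(2B)\subset B$, contrary to (b). So $W_k$ omits a point of $2B$, and inductively all these domains are simply connected. Points of $U_k$ first enter $B$ at time $n-k$. Hence the $U_k$ are pairwise disjoint, and so are the $W_k$.

Let $G_k$ be the Green function of $W_k$ with pole at $z_k$, and let $\operatorname{rad}$ denote conformal radius at the marked point. Since $z_k\notin8B$ and $W_k$ omits a point of $2B$, Koebe gives $G_k=O(1)$ on $4B\cap W_k$.

Let $\chi$ be a cutoff equal to 1 on $2B$ and supported in $4B$, with $\int|\nabla\chi|^2=O(1)$. Consider the difference of the Green functions of $W_k$ and $U_k$, the latter extended by zero. It has energy $2\pi\log(\operatorname{rad}W_k/\operatorname{rad}U_k)$. It minimizes energy among functions that vanish on $\partial W_k$ and equal $G_k$ on $W_k\cap\overline{2B}$. The competitor $\chi G_k$ has energy $\int_{W_k}G_k^2|\nabla\chi|^2$. By disjointness,
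$$\sum_k\log\frac{\operatorname{rad}W_k}{\operatorname{rad}U_k}=O(1).\tag{5.1}$$

Put $x_k=\operatorname{rad}W_k/r_k$. If $0\notin W_k$, then $\operatorname{rad}U_{k+1}/r_{k+1}=x_k$. At most one $W_k$ contains 0. For that one, Koebe and $|z_k|\ge\varepsilon r_k$ give
$$\operatorname{rad}U_{k+1}/r_{k+1}=x_ke^{G_k(-z_k)}\lesssim x_k(1+\Lambda x_k).$$
Since $\operatorname{rad}U_0=O(1)$, (5.1) yields $s/r_n\lesssim\Lambda$.

For the consequence, let $j\le n$ be the first index with $|z_j-z_n|\le t$. By (a), $j\ge1$ and $\varepsilon r_j\le t$. Apply the first assertion to $z_j$. ∎

### 5.2. A long almost periodic stretch

**Lemma 5.3.** *There is a quasi-polynomial $Q$ with the following property. For every integer $T\ge10$, if $N\ge QT^{(\log\Lambda)^C}$, then there are $1\le p\le n$ with $2Tn\le N$ and*
$$|z_{i+p}-z_i|\le Qr_i,\qquad Q^{-1}\le r_{i+p}/r_i\le Q\qquad(2n\le i\le Tn).\tag{5.2}$$

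*Proof.* By (a), $f^j$ is univalent on $B(z_0,\varepsilon/4)$. So $z_j'=f^j(z_0+\varepsilon/100)$ satisfies $\varepsilon r_j/200\le|z_j'-z_j|\le\varepsilon r_j/50$. For $m\le N$ put
$$X_m=\mathbb C\setminus\bigl(P_m\cup\{z_0',\dots,z_m'\}\bigr).$$
Let $R=C_1\log\log\Lambda$, where $C_1$ is a large constant. For $1\le j\le m$, the domain $X_m$ omits $z_j'$ and $z_i'$, where $z_i$ is a predecessor given by Lemma 5.2. By Schottky's theorem,
$$\text{the }X_m\text{-ball of radius }5R\text{ about }z_j\text{ lies in }B(z_j,Q_0r_j),\tag{5.3}$$
where $Q_0=\Lambda^{20}\exp(Ce^{5R})$ is quasi-polynomial.

*Balls have large area.* By (a), all but $Q_0^3$ indices have $r_j<\varepsilon^5/Q_0$. We claim that for such $j$, the $X_m$-ball of radius $R$ about $z_j$ has area at least 100.

Take a shortest geodesic from $z_j$ to the circle $|z-z_j|=1$, and consider its initial part of length $R$. Suppose a subsegment of large length $\ell$ lies in the Margulis thin part. In the standard collar or cusp coordinates, it crosses an essential annulus of bounded hyperbolic diameter and modulus $\gtrsim e^{\ell/2}$. By minimality, the geodesic does not cross back.

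By (5.3), this annulus lies in $B(z_j,\varepsilon^5)$. It therefore surrounds $z_j$, and it also surrounds a puncture. So it contains a round annulus centred at $z_j$, of nearly the same modulus, with inner radius in $[\varepsilon r_j/200,\varepsilon^5]$. By Lemma 5.2 the ratio of its radii is at most $\Lambda^5$, since otherwise it would contain some $z_i'$.

Hence $\ell\lesssim\log\log\Lambda$, with a constant independent of $C_1$. The initial part of the geodesic thus contains $\gtrsim C_1$ points of the thick part at mutual distance at least 1. This proves the claim when $C_1$ is large.

*A stable range of times.* Put $b(j,m)=\lambda_{X_m}(z_j)r_j$. The map $f:f^{-1}(X_{m+1})\to X_{m+1}$ is a covering, and $f^{-1}(X_{m+1})\subset X_m$. Hence
$$b(j+1,m+1)\ge b(j,m),\qquad b(j,m+1)\ge b(j,m).$$
By (2.1), $1\le b(0,1)\le b(j,m)\le400\Lambda$ for $j<m$.

Put $\beta(n)=b(n,2n)$ and $\sigma=e^{-10R}=(\log\Lambda)^{-10C_1}$. Among the numbers $n=\lceil2Q_0^3\rceil T^k$ with $k\lesssim\sigma^{-1}\log\Lambda$, one satisfies
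$$\beta(Tn)\le(1+\sigma)\beta(n).$$

The area of $X_{3n}$ is less than $38n$, while at least $n/2$ indices in $(n,2n]$ have balls of area at least 100. So there are $n<j<j+p\le2n$ with $z_j$ and $z_{j+p}$ at $X_{3n}$-distance at most $2R$.

For $0\le t\le Tn-j$, put $Y=f^{-t}(X_{3n+t})\subset X_{3n}$. Then
$$\frac{\lambda_Y(z_j)}{\lambda_{X_{3n}}(z_j)}=\frac{b(j+t,3n+t)}{b(j,3n)}\le\frac{\beta(Tn)}{\beta(n)}\le1+\sigma .$$
Lift the inclusion $Y\to X_{3n}$ to a self-map of $\mathbb D$ fixing 0. By Landau's theorem it has an inverse branch on a disc of radius $1-O(\sqrt\sigma)$. So the $Y$-distance from $z_j$ to $z_{j+p}$ is at most $2R+1$.

The same bound holds for $z_{j+t}$ and $z_{j+t+p}$ in $X_{3n+t}$. Now (5.3), applied at both points, and (a) give (5.2). ∎

### 5.3. Such a stretch is impossible

Enlarge $Q$ to an integer at least $\Lambda^{\kappa+20}$, and put
$$A=Q^{10},\qquad L_0=A^7,\qquad T=L_0^3 .$$
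To prove Proposition 5.1, it suffices to derive a contradiction from (5.2) for this $T$.

Put $g=f^p$ and $X=\mathbb C\setminus P_{2p}$. This domain is hyperbolic because $c\ne0$. Call $i\in[2n,Tn]$ *good* if $\lambda_X(z_{i+p})r_{i+p}\le A^{-3}$. The area of $X$ is at most $4\pi p$, so by (a) at most $L_0p$ indices are bad.

**Lemma 5.4.** *If $i$ is good, then $g$ is univalent on $B(z_i,Q^9r_i/4)$.*

*Proof.* Write $r=r_i$. By Koebe, it suffices to extend the inverse branch taking $z_{i+p}$ to $z_i$ over $B(z_{i+p},Ar)$. This is immediate unless the disc contains a point $y\in P_p$, so suppose it does. Put
$$\mathcal A_M=\{e^{-M}r<|z-y|<e^Mr\}.$$
Let $M$ be maximal with $\mathcal A_M\subset X$. Goodness and (2.1) give $M\ge A$. The domain $X'=g^{-1}(X)$ also omits $y$, and $\lambda_{X'}(z_i)r\le A^{-3}$. So likewise $\mathcal A_A\subset X'$.

The annulus $\mathcal A_{\sqrt A}$ contains $z_i$ and has $X'$-diameter $O(A^{-1/2})$. By (2.1), the $X$-distance from $z_{i+p}$ to $\partial\mathcal A_M$ is bounded below. Hence $\mathcal A_{\sqrt A}$ lies in a component $\mathcal A'$ of $g^{-1}(\mathcal A_M)$. It is essential there because $y\notin\mathcal A'$.

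The map $g$ sends the filled annulus $\mathcal A'$ properly onto $B(y,e^Mr)$, with some degree $m$. If $m=1$ we are done.

Suppose $m\ge2$, and put $t=e^{-\sqrt A/2}r$. The function $(g-y)^{1/m}$ is univalent on $\mathcal A'$. Teichmüller's theorem, applied to the image of $\{t<|z-y|<\varepsilon r\}$, gives
$$|g-y|\le Ar(C\Lambda t/r)^2<\varepsilon t/100\quad\text{on }B(y,t).$$
So $g$ has an attracting fixed point in $B(y,\varepsilon t/100)$. It also has a critical point there, in the bounded complementary component of $\mathcal A'$.

Uniformize the Fatou component by $\mathbb D$, with the fixed point at 0. By Schwarz's lemma, the first return map has a critical point of modulus at most $\varepsilon/20$. Cauchy's estimate then makes its multiplier smaller than $\varepsilon$ in modulus, contrary to regularity. ∎

**Proof of Proposition 5.1.** Let $i$ be good. By Lemma 5.4 and Proposition 4.1, $|g'(z_i)-1|>\varepsilon/8$. By Koebe, $|g'-g'(z_i)|<Q^{-2}$ on $B(z_i,Q^5r_i)$. So $g$ has exactly one fixed point $x_i$ in this disc, and $|x_i-z_i|\le Q^2r_i$.

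If $x_i$ were attracting, regularity would put $B(x_i,Q^4r_i)$ in its basin, contrary to (b). Hence
$$|g'(x_i)|\ge e^\varepsilon,\qquad r_{i+p}/r_i\ge|g'(x_i)|^{1/2}.$$
If $i+p$ is also good, uniqueness gives $x_{i+p}=x_i$.

Choose a residue class modulo $p$ with at most $L_0$ bad indices in $[2n,Tn]$. It has $L\ge(T-3)n/p$ terms, and its first term is some $i_0<3n$. It contains a run of $k\ge L/(4L_0)$ consecutive good terms. These share a fixed point $x$. Put $\rho=|g'(x)|$, and let $r$ be the value of $r_i$ at the last term of the run.

Along the class, good steps increase $r_i$, and bad steps decrease it by a factor of at most $Q$. By the choice of $T$,
$$|z_{i_0}-x|\le(LQ+Q^2)Q^{L_0}\rho^{-(k-1)/2}r\le\rho^{-k/4}r.\tag{5.4}$$

Let $p'$ be the exact period of $x$. For $0\le s<p'$, put $x^s=f^s(x)$ and $t_s=r|(f^s)'(x)|$. The maps $f^s$ and $f^{s+1}$ are univalent on $B(x,Q^8r)$ and commute with $g$. Hence $B(x^s,Q^3t_s)$ contains neither 0 nor a second fixed point of $g$. It follows that $t_s<\varepsilon^5$ and that the $p'$ discs $B(x^s,t_s)$ are disjoint.

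By (5.4), (a) and $x^s\in J_c$,
$$\varepsilon r_{i_0+s}\le|z_{i_0+s}-x^s|\le2\rho^{-k/4}t_s .$$
Apply Lemma 5.2 at successive scales. Each disc $B(x^s,t_s)$ then contains $\gtrsim k\log\rho/\log\Lambda$ orbit points with index less than $4n$. Regularity gives $\log\rho\ge\varepsilon p/p'$. Therefore
$$4n\gtrsim\frac{\varepsilon kp}{\log\Lambda}\gtrsim\frac{\varepsilon Tn}{L_0\log\Lambda},$$
which is false for $T=L_0^3$. ∎

## 6. Proof of Theorem 3

Hyperbolic distances in this section are taken in Fatou components.

**Claim.** Suppose $\operatorname{dist}(z,J_c)\ge\varepsilon/2$. Let $B\subset B(0,2R_0^2)$ be a simply connected domain in the Fatou set that

- contains the hyperbolic ball of radius $\varepsilon^4$ about $f^m(z)$;
- is disjoint from all its forward images;
- is at hyperbolic distance more than 2 from every attracting cycle of period at most $m$.

Then $m$ is quasi-polynomial.

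*Proof.* The pullbacks $U_j$ of $B$ along the orbit are disjoint, so $f^m:U_0\to B$ has degree at most two. The critical orbit meets $B$ at most once. By Schwarz–Pick, $U_0$ contains a disc about $z$ of radius $\gtrsim\varepsilon^5$.

In conformal coordinates, $f^m:U_0\to B$ is the identity or squaring. By Koebe, $U_0$ therefore contains a disc of radius $\gtrsim\varepsilon^5$ on which $f^m$ is univalent and omits the critical orbit. The orbit of its centre satisfies the hypotheses of Proposition 5.1, with $\varepsilon^6$ in place of $\varepsilon$. ∎

A regular map has no neutral cycle. By the Fatou–Sullivan classification, $z$ either escapes or converges to the unique attracting cycle.

If $z$ escapes, let $m$ be the first time with $|f^m(z)|>R_0$. For $m\ge1$, the Claim applies to $B=B(f^m(z),1)$.

Otherwise, let the cycle have period $p$ and multiplier $\rho$. Let $D(w)$ be the hyperbolic distance from $w$ to the cycle, with $D=\infty$ on non-periodic components. It does not increase along orbits. In the disc model, the return map $\phi$ satisfies
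$$|\phi(\xi)|\le|\xi|\,\frac{|\xi|+|\rho|}{1+|\rho||\xi|}.$$
Since $|\rho|\le e^{-\varepsilon}$, it follows that, when $D(w)$ is finite,
$$D(w)-D(f^p(w))\gtrsim\varepsilon\min(D(w),1).\tag{6.1}$$
So if $D(w)\gtrsim\varepsilon^2$, the hyperbolic ball of radius $\varepsilon^4$ about $w$ is disjoint from its forward images. In particular, the Claim bounds every $m$ with $D(f^m(z))>3$.

To bound $p$, take $m=p-1$. The first $p$ Fatou components along the orbit are distinct, so $f^m$ has degree at most two on the component of $z$. The image of $B(z,\varepsilon/2)$ therefore has hyperbolic diameter $\gtrsim\varepsilon^2$. Hence some $z'$ in this disc has $D(f^m(z'))\gtrsim\varepsilon^2$. No attracting cycle has period at most $m$, so the Claim applies to $z'$ and bounds $p$.

Once $D\le3$, (6.1) gives exponential convergence at rate $\gtrsim\varepsilon/p$ per iterate. Increasing $C$ completes the proof. ∎

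## 7. The algorithm

Write $F_j(z,c)=f_c^j(z)$, and let $\Delta(x,r)$ be the polydisc of radius $r$ about $x$. We apply the preceding results with $d+2$ in place of $d$.

Let $\varepsilon$ be small and dyadic. By Theorem 2, we can choose $\delta\asymp\varepsilon^2$ so that $\delta$-regular parameters fill at least half of every disc of radius $\varepsilon/16$. Let $N\ge1/\delta$ be the bound of Theorem 3 for $\delta$.

### Certificates

Consider the following conditions, each required throughout $\Delta(x,\varepsilon^4)$.

**(A)** For some $m\le N^3$, $|F_m|>R_0$.

**(B)** For $m=N^3$ and some $p\le N$, the functions $F_m,\dots,F_{m+p}$ are bounded by $2R_0$, and
$$|F_{m+p}-F_m|\le e^{-N^{3/2}},\qquad\Bigl|\prod_{i<p}2F_{m+i}\Bigr|\le1-\varepsilon^3 .$$

Condition (A) implies escape. Under (B), $|(f_c^p)''|\le C^p$ within distance $C^{-p}$ of $F_m$. So $f_c^p$ contracts the disc of radius $\varepsilon^3C^{-p}/2$ about $F_m$ into itself. Either condition therefore implies that $\Delta(x,\varepsilon^4)$ misses $\mathbb J$.

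Conversely, suppose $\Delta(x,\varepsilon)$ misses $\mathbb J$. The $F_j$ locally omit two holomorphically moving repelling periodic points, so they form a normal family. Hence either all orbits in the polydisc escape, or all are bounded.

*Escaping orbits.* The Green function $G=\lim2^{-j}\log|F_j|$ is positive and pluriharmonic. Theorem 3 at a nearby regular parameter, together with Harnack's inequality, gives $G(x)\gtrsim2^{-N}$.

So the first $m$ with $|F_m(x)|>2R_0$ is at most $N+O(1)$. By Harnack again, $F_0,\dots,F_m$ are $O(1)$ on $\Delta(x,\varepsilon/2)$. Thus $|F_m|>2R_0-O(\varepsilon^3)$ on $\Delta(x,\varepsilon^4)$, and (A) holds.

*Bounded orbits.* All $F_j$ are bounded by $R_0$. By Theorem 3 and Vitali's theorem, the points of $\Delta(x,\varepsilon/2)$ with regular parameter are attracted to cycles of one common period $p\le N$. At those points, $|F_{j+p}-F_j|\lesssim e^{-j/N}$ for $j\ge N$.

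They occupy a definite proportion of the volume. The sub-mean inequality for $\log|F_{j+p}-F_j|$ therefore gives an absolute $\alpha>0$ with
$$|F_{j+p}-F_j|\lesssim e^{-\alpha j/N}\quad\text{on }\Delta(x,\varepsilon/8).$$
For $m=N^3$, the sequence $F_{m+kp}$ thus converges there to a holomorphic periodic point $\xi$, and $|\xi-F_m|\lesssim Ne^{-\alpha N^2}$.

The multiplier $\rho=(f_c^p)'(\xi)$ satisfies $|\rho|\le1$. Otherwise orbits on an open set would land exactly on $\xi$, and Baire's theorem would give $F_{j+p}\equiv F_j$ for some $j$. Also $|\rho|\le e^{-\delta}$ somewhere in $\Delta(x,\varepsilon/16)$. By Schwarz–Pick, $1-|\rho(x)|\gtrsim\varepsilon^2$.

The product in (B) differs from $\rho$ by $O(C^Ne^{-\alpha N^2})$, and $\rho$ varies by $O(\varepsilon^3)$ on $\Delta(x,\varepsilon^4)$. So (B) holds.

### Checking the certificates

Represent $F_j$ by its Taylor series at $x$, using the $\ell^1$ norm of the coefficients at radius $\varepsilon/4$. Iterate $F_{j+1}=F_j^2+c$. At each step, truncate at total degree $M=N^4$, round to $2M$ bits, and carry a rigorous error bound. Stop at step $N^3+N$, or earlier if the norm or the error exceeds a suitable constant.

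As long as the true functions are $O(1)$ on $\Delta(x,\varepsilon/2)$, their norms are $O(1)$ and their tails are $O(M2^{-M})$. The error after $j$ steps is then at most $C^jM^{O(1)}2^{-M}$. The product in (B) is enclosed in the same way.

Bound each required expression on $\Delta(x,\varepsilon^4)$ using its constant term and the sum of the absolute values of its other terms. *Accept* $x$ if these bounds prove (A) or (B). In both cases above, Cauchy's estimates show that the margins suffice. The test takes $N^{O(1)}$ bit operations, and
$$\Delta(x,\varepsilon)\cap\mathbb J=\emptyset\ \Longrightarrow\ x\text{ is accepted}\ \Longrightarrow\ \Delta(x,\varepsilon^4)\cap\mathbb J=\emptyset .$$

**Proof of Theorem 1.** Given $x_0$ and $n$, take a small dyadic $\varepsilon\asymp2^{-n}$ with $\varepsilon\le2^{-n-3}$. Run the test on an $\varepsilon^4/2$-net of $B(x_0,2^{-n})$. Output 0 if every point is accepted, and 1 otherwise.

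The two implications show that the answer is correct. The total time is $(N/\varepsilon)^{O(1)}=2^{n^{O(1)}}$. For $\mathbb K$, use only certificate (A). ∎

**Proof of Corollary 4.** Fix $c$, take a small $\varepsilon\le\min(2^{-k},2^{-n-3})$ comparable to this minimum, and run the same test in the variable $z$ alone. Theorem 3 now applies directly at $c$. By Theorem 2, almost every $c$ is $2^{-k}$-regular for some $k$. ∎
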